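\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Ag}{\mathscr{A}_g}
\newcommand{\tAg}{\widetilde{\mathscr{A}}_g}
\newcommand{\sX}{\mathbf{X}}
\newcommand{\sY}{\mathbf{Y}}
\newcommand{\sZ}{\mathbf{Z}}
\newcommand{\sW}{\mathbf{W}}
\newcommand{\sF}{\mathbf{F}}
\newcommand{\Gar}{G^{\mathrm{ar}}}
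\newcommand{\Gst}{G^{\mathrm{st}}}
\newcommand{\Gco}{G^{\mathrm{co}}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{$\ell$-adic monodromy and the mod $p$ Andr\'e--Oort conjecture for all Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a characteristic $p$ analogue of the Andr\'e--Oort conjecture for arbitrary subvarieties $X$ of the Siegel modular variety over $\overline{\bF}_p$, with no condition on the genus, the prime or the Newton polygon. Outside a hypersurface section whose degree is polynomial in $\deg X$, every special subvariety of $X$ has its monodromy inside a single normal subgroup $N$ of the monodromy group of $X$. The group $N$ has a model over $\bQ$, and $X$ is stable under the Hecke correspondences coming from its unipotent elements. On the ordinary locus we deduce Jiang's mod $p$ Andr\'e--Oort conjecture, by way of a proof of Chai's Tate-linear conjecture.
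\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Andr\'e--Oort conjecture describes the Zariski closure of a collection of special subvarieties of a Shimura variety. For the Siegel modular variety in characteristic $0$ it is a theorem of Tsimerman \cite{Ts}. This paper is about the same question over $\bF=\overline{\bF}_p$.

Let $\Ag$ be the Siegel modular variety over $\bF$, with a level structure prime to $p$. A closed irreducible subvariety of $\Ag$ is \textbf{special} if it is an irreducible component of the reduction of a special subvariety in characteristic $0$. Every ordinary point is special, so one has to work with special subvarieties of positive dimension. For the ordinary locus and odd $p$, Jiang proposed the following statement.

\begin{conj}[{\cite[Conjecture 1.2]{J1}}]\label{conj:AO}
Let $X$ be a closed irreducible subvariety of the ordinary locus of $\Ag$ in which the positive dimensional special subvarieties are Zariski dense. Then $X$ is quasi-weakly special. That is, $X$ lies in a special subvariety which is an almost product of special subvarieties $Y_1$ and $Y_2$ with $\dim Y_1>0$, and $X$ is an almost product of $Y_1$ and a subvariety of $Y_2$.
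\end{conj}

Jiang proved this inside products of GSpin Shimura varieties \cite[Theorem 1.7]{J1}. In \cite{J2} he derived it from a characteristic $p$ Mumford--Tate conjecture. This gave it for $g\leq5$, for subvarieties whose formal germ lies in no proper Serre--Tate subtorus, and in several other cases. A different analogue, for reductions of Galois orbits of CM points, is studied in \cite{ER}.

The proofs in \cite{J1,J2} run through Serre--Tate coordinates and are confined to the ordinary locus. This is a serious restriction, because the reduction of a Shimura variety often has no ordinary points. Moreover, the conjecture becomes false if one simply deletes the word ``ordinary''.

\begin{example}\label{ex:nonordinary}
Let $g\geq2$ and let $E$ be a supersingular elliptic curve. The prime-to-$p$ Hecke translates of $\{E\}\times\mathscr{A}_{g-1}$ are special and nowhere ordinary. Let $X$ be a component of their Zariski closure. By Lemma~\ref{lm:bounded} below, the monodromy group of $X$ is normal in $\Sp_{2g}$, so it equals $\Sp_{2g}$. Hence $X\neq\Ag$ lies in the reduction of no proper special subvariety.
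\end{example}

What survives in this example is Hecke symmetry. We show that this is the general answer.

\subsection{Main results I: the Andr\'e--Oort conjecture}
Let $\pi:\tAg\to\Ag$ be the limit over all prime-to-$p$ levels. The group $\Sp_{2g}(\bA_f^p)$ acts on $\tAg$. A \textbf{sheet} over a closed irreducible subvariety $X\subseteq\Ag$ is an irreducible component $\sX$ of $\pi^{-1}(X)$. For $\ell\neq p$, a sheet realizes the connected geometric $\ell$-adic monodromy group of $X$ as a semisimple subgroup $G_\ell(\sX)\subseteq\Sp_{2g,\bQ_\ell}$. For a semisimple group $G$ over $\bQ_\ell$, let $G^+\subseteq G(\bQ_\ell)$ be the subgroup generated by the unipotent elements.

\begin{defn}
We call $X$, or $\sX$, \textbf{weakly special} if $\sX$ is stable under $G_\ell(\sX)^+$ for all $\ell\neq p$. We call $X$ \textbf{isotrivial} if the groups $G_\ell(\sX)$ are trivial.
\end{defn}

Special subvarieties are weakly special, and so are the components of their intersections with closures of Newton strata, Ekedahl--Oort strata or central leaves (Proposition~\ref{prop:special}). For generically ordinary subvarieties the two notions agree (Theorem~\ref{Main:ordinary}). A subvariety is isotrivial if and only if its geometric generic abelian variety is isogenous to one defined over $\bF$ \cite[Theorem 2.1]{Oo74}. Isotrivial subvarieties play the role of points, and the generically ordinary ones are points.

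Degrees are taken with respect to the Hodge line bundle. The constant $c$ below depends only on $g$, and $C$ depends only on $g$, $p$ and the level.

\begin{theorem}[Andr\'e--Oort for all Newton strata]\label{Main:AO}
Let $p$ be any prime, let $X\subseteq\Ag$ be any closed irreducible subvariety, and let $\sX$ be a sheet over $X$. There exist a semisimple group $N$ over $\bQ$, isomorphisms of $N_{\bQ_\ell}$ with normal subgroups $N_\ell\subseteq G_\ell(\sX)$ for all $\ell\neq p$, and a hypersurface section $X'\subsetneq X$ with
\[\deg X'\leq C(\deg X)^c,\]
such that the following hold.
\begin{enumerate}
\item The sheet $\sX$ is stable under $N_\ell^+$ for all $\ell\neq p$.
\item The images of the weakly special sheets $\sF\subseteq\sX$ with $G_\ell(\sF)=N_\ell$ for all $\ell\neq p$ are Zariski dense in $X$.
\item Every weakly special sheet $\sZ\subseteq\sX$ whose image is not contained in $X'$ satisfies $G_\ell(\sZ)\subseteq N_\ell$ for all $\ell\neq p$.
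\end{enumerate}
\end{theorem}

The group $N$ takes the place of the special factor $Y_1$ in Conjecture~\ref{conj:AO}.

\begin{corollary}\label{Main:cor}
The non-isotrivial weakly special subvarieties of $X$ are Zariski dense in $X$ if and only if $N\neq1$. If they are dense and $G_\ell(\sX)$ is almost simple for some $\ell$, then $X$ is weakly special. In all cases, the Zariski closure of their union has degree at most $C(\deg X)^c$.
\end{corollary}

For instance, suppose that $X$ has monodromy $\Sp_{2g}$ and contains a dense collection of non-isotrivial special subvarieties. Then $X$ is stable under $\Sp_{2g}(\bA_f^p)$. For odd $p$, the Hecke orbit theorem \cite{DvH} then shows that $X$ is a union of components of central leaves. In characteristic $0$, the counterpart of Theorem~\ref{Main:AO} is due to Ullmo \cite{Ul}, and degree bounds are given in \cite{DJK,BD}.

\subsection{Main results II: rational models and the ordinary locus}
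The group $N$ is supplied by the following theorem of Mumford--Tate type. As in the conjecture of Jiang and Shankar \cite{JS}, the rational structure comes from the endomorphisms of one closed fiber.

\begin{theorem}[$\subseteq$ Theorem~\ref{thm:model}]\label{Main:MT}
Suppose that, for one prime $\ell\neq p$, the group $G_\ell(\sX)$ has no anisotropic factor and $\sX$ is stable under $G_\ell(\sX)^+$. Then $X$ is weakly special. Moreover, there are a closed point $y$ of $\sX$ and a semisimple $\bQ$-subgroup $I\subseteq\End^0(A_y)^\times$ with $I_{\bQ_{\ell'}}=G_{\ell'}(\sX)$ for all $\ell'\neq p$.
\end{theorem}

To compare Theorem~\ref{Main:AO} with Conjecture~\ref{conj:AO}, we must lift subvarieties to characteristic $0$. Following Chai \cite{Ch03}, call a subvariety \textbf{Tate-linear} if its completion at some ordinary point is a subtorus of the Serre--Tate formal torus. Chai conjectured that Tate-linear subvarieties are special. Jiang proved this inside products of GSpin Shimura varieties \cite{J1}, and for proper subvarieties with unramified $p$-adic monodromy \cite{J2}. See also \cite{Qiu}.

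\begin{theorem}[$=$ Corollary~\ref{cor:ordinary} $+$ Theorem~\ref{thm:ordinaryAO}]\label{Main:ordinary}
For a generically ordinary closed irreducible subvariety of $\Ag$, being special, weakly special and Tate-linear are equivalent. Conjecture~\ref{conj:AO} holds for all $g$ and all odd $p$.
\end{theorem}

We note what is not proved. We obtain the Mumford--Tate conjecture of \cite{J1} for no subvarieties other than the special ones. Outside the ordinary locus we do not construct a product decomposition of $X$. Theorem~\ref{Main:AO} puts no constraint on isotrivial subvarieties, and we do not know whether $C$ can be taken independent of $p$.

\subsection{Proof strategies}
Theorem~\ref{Main:AO} is proved without canonical coordinates or crystalline monodromy. Its main external ingredients are:
\begin{enumerate}
\item Tits' theorem on open subgroups of simple $\ell$-adic groups \cite{Pr};
\item the independence of $\ell$ of monodromy groups \cite{Dr};
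\item the isogeny theorem in characteristic $p$ \cite{Za};
\item the Ekedahl--Oort stratification \cite{Oo01}.
\end{enumerate}

The basic case is that of an $X$ which has monodromy $\Sp_{2g}$ and is not Hecke stable. Let $Z\subseteq X$ be special, with monodromy isotropic at $\ell$. Then $Z$ is stable under a one-parameter unipotent subgroup of $\Sp_{2g}(\bQ_\ell)$. However complicated $Z$ is, this subgroup has elements of every size. An element of size polynomial in $\ell\deg X$ moves the sheets of $X$. So $Z$ lies in the singular locus of $X$ or in a Hecke translate of $X$ of controlled degree.

The difficulty is that no fixed $\ell$ works for all $Z$. For example, $Z$ might run through Shimura curves whose discriminants are divisible by all small primes. We handle this in three steps.
\begin{itemize}
\item A subvariety $Y$ that is stable under a simple factor of its monodromy group contains a finite orbit of that factor (\S\ref{sub:EO}).
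\item Such an orbit puts a $\bQ$-structure on the factor, and this transfers stability from one prime to all others (\S\ref{sub:Qgroup}).
\item The resulting $\bQ$-group is isotropic at a prime of size $O(\log(2\deg Y))$ (\S\ref{sub:small}).
\end{itemize}
For a maximal $Y$ between $Z$ and $X$, the unipotent argument gives $\deg Y\leq C(\ell\deg X)^c$, while the last step gives $\ell\leq C\log(2\deg Y)$. Together these bound $\ell$ in terms of $X$ alone.

Several ideas are borrowed. Cutting a subvariety with its Hecke translates goes back to Edixhoven, see \cite{EY,KY}. Unipotent subgroups were brought into the subject by Clozel and Ullmo \cite{CU}, through ergodic theory. The local stabilizer principle, and the normality of the monodromy of Hecke stable subvarieties, are due to Chai \cite{Ch95,Ch05}. The use of Ekedahl--Oort strata to find finite Hecke orbits is due to Chai and Oort. Our construction of the $\bQ$-group adapts an argument of Tate and Kisin \cite{Ki}. A logarithmically small good prime is used in a similar way in \cite{EMMV}.

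For Theorem~\ref{Main:ordinary} we combine Frobenius tori with Chai's rigidity theorem, as van Hoften does in \cite{vH}. We then algebraize the canonical lift of a Tate-linear subvariety by an auxiliary polynomial argument in the tradition of \cite{Bo}. The overconvergence of this lift is also observed, in another form, in \cite{J2}.

\subsection{Organization of the paper}
In \S\ref{sec:prelim} we collect facts on sheets and degrees. In \S\ref{sec:mono} we study the simple factors of the monodromy group that stabilize a sheet. In \S\ref{sec:rational} we show that they come from groups over $\bQ$ and prove Theorem~\ref{Main:MT}. Theorem~\ref{Main:AO} is proved in \S\ref{sec:AO}, and Theorem~\ref{Main:ordinary} in \S\ref{sec:ordinary}.

\subsection{Notations and conventions}
\begin{itemize}
\item (Level) The variety $\Ag$ has symplectic level $n$, where $n$ is prime to $p$ and divisible by two distinct odd primes. Our statements are insensitive to raising the level.
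\item (Primes) The letters $\ell,\ell'$ denote primes different from $p$.
\item (Constants) The constants $c=c(g)$ and $C=C(g,n,p)$ may change from line to line. They never depend on $\ell$.
\item (Sheets) Sheets are written in boldface, and their images in $\Ag$ in the corresponding italic letter.
\item (Groups) A simple factor of a semisimple group over a field $k$ is an almost $k$-simple connected normal subgroup.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
\subsection{Hecke correspondences and degrees}\label{sub:Hecke}
Fix a trivialization of $\bA_f^p(1)$ over $\bF$. The group $\bG=\Sp_{2g}(\bA_f^p)$ acts on $\tAg$ on the right, and $\pi$ is a pro-\'etale Galois cover whose group is the principal congruence subgroup $K$ of level $n$. We regard $\Sp_{2g}(\bQ_\ell)$ as a subgroup of $\bG$.

A geometric point $z$ of $\tAg$ is a principally polarized abelian variety $A_z$ with a symplectic basis of its prime-to-$p$ Tate module. So $\End(A_z)$ is a subring of $M_{2g}(\bA_f^p)$, which depends only on the underlying point of the scheme $\tAg$. The stabilizer of $z$ in $\bG$ is
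\[\Gamma_z=\{\gamma\in\End(A_z)\otimes\bZ_{(p)}:\gamma^\dagger\gamma=1\}.\]

For a neat compact open subgroup $K'\subseteq\bG$, the Hodge bundle $\omega$ extends to an ample line bundle on the minimal compactification of $\tAg/K'$. Changes of level and Hecke translations extend to finite maps between these compactifications, compatibly with $\omega$ \cite[\S7.2]{Lan}. The \textbf{degree} of an irreducible subvariety is the $\omega$-degree of its closure, which is a positive integer. The degree of a closed set is the sum of the degrees of its components. Hypersurfaces refer to a fixed projective embedding of $\Ag$ by a power of $\omega$.

For $h\in\Sp_{2g}(\bQ_\ell)$, let $\|h\|=\|h^{-1}\|$ be the largest $\ell$-adic absolute value of an entry of $h$. We have $[K:K\cap hKh^{-1}]\leq\|h\|^c$, and there are at most $CR^c$ cosets $hK$ with $\|h\|\leq R$. Therefore
\begin{equation}\label{eq:translates}
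\deg\bigcup_{\|h\|\leq R}\pi(\sX h)\leq CR^c\deg X.
\end{equation}

The finitely many Ekedahl--Oort strata of $\Ag$ are locally closed and Hecke stable. The boundary of a stratum is a union of strata of smaller dimension. On each stratum, some positive power of $\omega$ has a nowhere vanishing section that is built from $A[p]$ and is therefore Hecke invariant. See \cite{Oo01,Box}.

\subsection{Sheets}
The sheets are exactly the closed irreducible subsets of $\tAg$. Let $S_\sX\subseteq\bG$ be the stabilizer of $\sX$ and put $K_\sX=S_\sX\cap K$. Then $K_\sX$ is the Galois group of the function field of $\sX$ over that of $X$, and $S_\sX$ is closed in $\bG$.

\begin{lemma}\label{lm:sheets}
Let $\sX$ be a sheet.
\begin{enumerate}
\item Only finitely many sheets over $X$ pass through a given point, and only one if the point lies over the smooth locus of $X$. A geometric fiber of $\sX\to X$ is a finite union of $K_\sX$-orbits. If $\sZ\subseteq\sX$, then $K_\sZ\cap K_\sX$ has finite index in $K_\sZ$.
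\item Let $K'\subseteq K$ be open and let $\widetilde E$ be the preimage of a closed set $E\subseteq\tAg/K'$. The irreducible components of $\sX\cap\widetilde E$ form finitely many orbits under $K_\sX\cap K'$. If $K'=K$ and $E$ is cut out by equations of degree at most $t$, there are at most $Ct^c\deg X$ orbits. If $K'=K$ and $E$ is a hypersurface section not containing $X$, each component is a sheet over a component of $X\cap E$.
\item For $\gamma\in\bG$, the irreducible components of $\sX\cap\Fix(\gamma)$ have finitely many images in $\Ag$.
\item For a closed point $x$ of $\sX$, the subgroup $\Gamma_x\cap S_\sX$ is $p$-adically closed in $\Gamma_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pull $\pi$ back to the normalization $X^\nu$ of $X$. The connected components of the pullback are irreducible, and they correspond to the sheets over $X$. The component $\sX^\nu$ corresponding to $\sX$ is a $K_\sX$-torsor over $X^\nu$ and surjects onto $\sX$. This gives the first two assertions of (1). The third follows because $K_\sZ$ permutes the sheets over $X$ that contain $\sZ$.

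For (2), consider the preimage of $E$ in the variety $\sX^\nu/(K_\sX\cap K')$. It has finitely many components, and $K_\sX\cap K'$ acts transitively on the components of the preimage in $\sX^\nu$ of each of them. Every component of $\sX\cap\widetilde E$ is the image of one of these. The remaining assertions follow from the theorems of B\'ezout and Krull on $X^\nu$.

For (3), the locus where $\pi(z\gamma)=\pi(z)$ has the form $\widetilde E$. On it we can write $z\gamma=z\kappa(z)$ with a continuous map $\kappa:\widetilde E\to K$, which is constant on irreducible subsets. So the components of $\sX\cap\Fix(\gamma)$ are among those of $\sX\cap\widetilde E$.

For (4), distinct sheets over $X$ have no formal branch in common. Hence $\gamma\in\Gamma_x$ stabilizes $\sX$ if and only if it stabilizes the formal germ of $\sX$ at $x$. By the Serre--Tate theorem, $\Gamma_x$ acts on the completed local ring of $\tAg$ at $x$ through a continuous action of the automorphism group of the polarized $p$-divisible group. The stabilizer of an ideal in that group is closed.
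\end{proof}

\begin{lemma}\label{lm:volume}
Let $Q\subseteq S_\sX$ be a compact subgroup of $\Sp_{2g}(\bQ_\ell)K$ that contains an open subgroup $K_1$ of $K_\sX$. Then $[Q:K_1]\leq[K_\sX:K_1]\deg X$.
\end{lemma}
\begin{proof}
The group $Q$ lies in a compact open subgroup $K'$ that agrees with $K$ away from $\ell$. It is neat by our choice of $n$. Let $X_1$ be the image of $\sX$ in $\tAg/K'$. Computing the degree of the image of $\sX$ at level $K\cap K'$ in two ways gives
\[[S_\sX\cap K':K_\sX\cap K']\deg X_1=[K_\sX:K_\sX\cap K']\deg X.\]
Multiply by $[K_\sX\cap K':K_1]$ and use $\deg X_1\geq1$.
\end{proof}

\subsection{Unipotent subgroups}\label{sub:unip}
A \textbf{unipotent line} is a subgroup $U=\exp(\bQ_\ell\nu)$ of $\Sp_{2g}(\bQ_\ell)$ with $\nu\neq0$ nilpotent. Put $U_0=U\cap K$, and let $U_m\subseteq U$ be the subgroup containing $U_0$ with index $\ell^m$. Expanding the powers of a generator of $U_0$ by the binomial theorem gives
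\begin{equation}\label{eq:norm}
\|u\|\leq C\ell^{2gm}\qquad(u\in U_m).
\end{equation}
In an algebraic representation, a vector with bounded $U$-orbit is fixed by $U$, since a bounded polynomial on $\bQ_\ell$ is constant.

If $G$ is semisimple over $\bQ_\ell$, then $G^+$ is the product of the groups $M^+$, where $M$ runs over the isotropic simple factors. Each $M^+$ is open and Zariski dense in $M(\bQ_\ell)$. Tits' theorem \cite{Pr} says that an open subgroup of $M(\bQ_\ell)$ is either compact or contains $M^+$.

\section{Monodromy and stable factors}\label{sec:mono}
\subsection{Monodromy groups and independence of $\ell$}\label{sub:mono}
By definition, $G_\ell(\sX)$ is the identity component of the Zariski closure of the image of $K_\sX$ in $\Sp_{2g}(\bQ_\ell)$. It is semisimple \cite[1.3.9, 3.4.1]{De80}, so this image is open in its Zariski closure.

Let $\Gar_\ell(\sX)\subseteq\GSp_{2g,\bQ_\ell}$ be the connected arithmetic monodromy group of a model of $X$ over a finite field. For a closed point $x$ of $\sX$, let $T_x\subseteq\End^0(A_x)^\times$ be the Frobenius torus, that is, the identity component of the Zariski closure of the group generated by a Frobenius endomorphism. It is a torus over $\bQ$, and
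\[\Gar_\ell(\sX)=G_\ell(\sX)\,T_{x,\bQ_\ell}.\]
This is a reductive group with derived group $G_\ell(\sX)$. Replacing $\sX$ by $\sX h$ conjugates both groups by $h$, so $S_\sX$ normalizes them. By Lemma~\ref{lm:sheets}(1), both groups increase with $\sX$. By the isogeny theorem of Tate, Zarhin and Mori \cite{Za}, the commutant of $\Gar_\ell(\sX)$ is $\End(A_\eta)\otimes\bQ_\ell$, where $\eta$ is a geometric generic point of $\sX$.

Call a closed point $x$ of $\sX$ \textbf{regular} if it lies over the smooth locus of $X$ and $T_{x,\bQ_\ell}$ is a maximal torus of $\Gar_\ell(\sX)$. This condition is independent of $\ell$, and the images of the regular points are Zariski dense in $X$. This is due to Serre, see \cite[\S4.2]{DA}. In particular $G_\ell(\sX)$ is split for infinitely many $\ell$.

Choose a finite \'etale cover of the smooth locus of $X$, dominated by $\sX$, and a model $X_1$ of it over a finite field, such that the arithmetic monodromy groups of $X_1$ are connected.

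\begin{theorem}[{Drinfeld \cite[Theorem 1.4.1, \S6, \S7]{Dr}}]\label{thm:Drinfeld}
There are a connected reductive group $\mathcal G$ over $\overline{\bQ}$ and semisimple conjugacy classes $c_y\subseteq\mathcal G(\overline{\bQ})$, indexed by the closed points of $X_1$, with the following property. For every $\ell$ and every embedding $\lambda:\overline{\bQ}\to\overline{\bQ}_\ell$, there is an isomorphism $\mathcal G\otimes_\lambda\overline{\bQ}_\ell\simeq\Gar_\ell(\sX)_{\overline{\bQ}_\ell}$ taking each $c_y$ to the Frobenius class at $y$. If $X_1$ is a curve, the same holds at $p$ for the overconvergent crystalline monodromy group.
\end{theorem}

Let $\mathbf I$ index the simple factors of $\mathcal G^\der$, and let $\mathfrak g_{i,\lambda}$ be the corresponding simple ideals of $\Lie G_\ell(\sX)_{\overline{\bQ}_\ell}$. For fixed $i$, the $\mathfrak g_{i,\lambda}$ form a compatible system of lisse sheaves of weight $0$ on $X_1$.

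If $x$ is regular, the theorem puts on $X^*(T_{x,\overline{\bQ}})$ a root datum that is independent of $\lambda$, and hence stable under $\Gal(\overline{\bQ}/\bQ)$. The irreducible components of its root system are indexed by $\mathbf I$. The resulting Galois action on $\mathbf I$ is the one given by changing $\lambda$, so it does not depend on $x$. A Galois stable subset $\Psi\subseteq\mathbf I$ defines normal subgroups $G_\ell^\Psi\subseteq G_\ell(\sX)$ whose dimension is independent of $\ell$.

\begin{lemma}\label{lm:Galois}
The following subsets of $\mathbf I$ are independent of $\ell$ and $\lambda$, and hence Galois stable.
\begin{enumerate}
\item For a sheet $\sZ\subseteq\sX$ whose image meets the smooth locus of $X$: the set $\Psi_\sZ$ of those $i$ for which $G_\ell(\sZ)$ acts nontrivially on $\mathfrak g_{i,\lambda}$.
\item For a prime divisor on a normal compactification of $X_1$: the set of those $i$ for which the logarithm of the inertia action has a nonzero component in $\mathfrak g_{i,\lambda}$.
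\end{enumerate}
\end{lemma}
\begin{proof}
(1) Restrict the sheaves to a finite \'etale cover of a smooth open part of $Z$ on which the geometric monodromy is connected. The action is trivial if and only if the top cohomology with compact support has dimension equal to the rank. By purity, this dimension can be read off from the $L$-function.

(2) Inertia acts unipotently because of the level structure, so the sheaves are tame along the divisor. By Abhyankar's lemma we may restrict to a curve meeting the divisor transversally at a general point, with residue field $\bF_q$. If the logarithm of inertia has a nonzero component in $\mathfrak g_{i,\lambda}$, this component is an eigenvector of a local Frobenius element with eigenvalue $q^{\pm1}$. If the component is zero, then $\mathfrak g_{i,\lambda}$ is unramified there and all eigenvalues have weight $0$ \cite[1.8.10]{De80}. The local Frobenius eigenvalues are independent of $\lambda$ by \cite[Th\'eor\`eme 9.8]{De73}.
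\end{proof}

\subsection{Stable factors}
\begin{lemma}\label{lm:open}
The group $K_\sX\cap G_\ell(\sX)(\bQ_\ell)$ is open in $G_\ell(\sX)(\bQ_\ell)$.
\end{lemma}
\begin{proof}
Let $P$ be a pro-$\ell$ Sylow subgroup of $K_\sX$. Its image in $\Sp_{2g}(\bQ_\ell)$ has Lie algebra $\Lie G_\ell(\sX)$, which is perfect. For $\ell'\neq\ell$, its image in $\Sp_{2g}(\bZ_{\ell'})$ is a finite $\ell$-group. Such a group is monomial over $\overline{\bQ}_{\ell'}$, so it has derived length at most $2g$. Hence the $2g$-th closed derived subgroup of $P$ lies in $\Sp_{2g}(\bQ_\ell)$, and its Lie algebra is still $\Lie G_\ell(\sX)$.
\end{proof}

\begin{defn}
A \textbf{stable factor} of $\sX$ at $\ell$ is an isotropic simple factor $M$ of $G_\ell(\sX)$ with $M^+\subseteq S_\sX$. We write $\Gst_\ell(\sX)$ for the product of the stable factors, and $\Gco_\ell(\sX)$ for the product of the other simple factors.
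\end{defn}

\begin{lemma}\label{lm:bounded}
\begin{enumerate}
\item The group $S_\sX\cap\Gco_\ell(\sX)(\bQ_\ell)$ is compact. In particular, a unipotent line in $G_\ell(\sX)$ stabilizes $\sX$ if and only if it lies in $\Gst_\ell(\sX)$.
\item Let $U\subseteq\Sp_{2g}(\bQ_\ell)$ be a unipotent line such that the sheets $\sX u$, $u\in U$, have finitely many images in $\Ag$. Then $U$ normalizes $\Gar_\ell(\sX)$ and centralizes $\Gco_\ell(\sX)$. If moreover $U\subseteq G_\ell(\sX)$, then $U$ stabilizes $\sX$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each simple factor $M$ of $\Gco_\ell(\sX)$, the group $S_\sX\cap M(\bQ_\ell)$ is open by Lemma~\ref{lm:open}. It is compact, by Tits' theorem if $M$ is isotropic and trivially otherwise. These groups are permuted by $S_\sX$, so their logarithms span an $S_\sX$-stable lattice in $\Lie\Gco_\ell(\sX)$. This proves (1).

In (2), the sheets over a given subvariety form one $K$-orbit. So $U=U^{-1}\subseteq B\,S_\sX$ for a compact set $B$. An automorphism of a connected reductive group has determinant $\pm1$ on its Lie algebra. Hence $S_\sX$ fixes, up to sign, a generator of $\det\Lie\Gar_\ell(\sX)$. The $U$-orbit of this vector is bounded, so $U$ fixes it and normalizes $\Gar_\ell(\sX)$. Likewise, the lattice constructed above has bounded $U$-orbit, so $U$ fixes it pointwise.
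\end{proof}

\begin{corollary}\label{cor:dichotomy}
Let $M$ be a stable factor of $\sX$ at $\ell$. Let $\sW\subseteq\sX$ be a sheet whose $M^+$-translates have finitely many images in $\Ag$. Then either $M$ is a stable factor of $\sW$, or $M$ centralizes $\Gar_\ell(\sW)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lm:bounded}(2), $M$ normalizes $\Gar_\ell(\sW)$. Conversely, $\Gar_\ell(\sW)\subseteq\Gar_\ell(\sX)$ normalizes $M$. So their commutator is trivial or equal to $M$. In the second case $M$ is a simple factor of $G_\ell(\sW)$. It is not centralized by $M^+$, so it is stable by Lemma~\ref{lm:bounded}(2).
\end{proof}

\begin{proposition}\label{prop:special}
Special subvarieties are weakly special. If $Y$ is weakly special and $E\subseteq\Ag$ is closed and Hecke stable, then the components of $Y\cap E$ are weakly special.
\end{proposition}
\begin{proof}
Let $Z$ be a component of the reduction of a special subvariety $\mathcal S$ with generic Mumford--Tate group $L$. The tower and its $\bG$-action extend over $W(\bF)$. Choose a geometric component $\widetilde{\mathcal S}$ of the preimage of $\mathcal S$, and a sheet $\sZ$ over $Z$ in its reduction. By strong approximation, $\widetilde{\mathcal S}$ is stable under $(L^\der_{\bQ_\ell})^+$. So the translates of $\sZ$ under this group lie over the finitely many components of the reduction of $\mathcal S$. By specialization of monodromy and Deligne's theorem on absolute Hodge classes, $\Gar_\ell(\sZ)$ lies in $L_{\bQ_\ell}$. (This is the $\ell$-adic half of the proof of \cite[Proposition 4.6]{J1}, which does not use ordinarity.) Lemma~\ref{lm:bounded}(2) now shows that $\sZ$ is weakly special, and that
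\begin{equation}\label{eq:special}
\Gar_\ell(\sZ)\text{ is a subgroup of }L_{\bQ_\ell}\text{ normalized by }(L^\der_{\bQ_\ell})^+.
\end{equation}

For the second assertion, let $\sZ$ be a component of $\sY\cap\pi^{-1}(E)$. The group $G_\ell(\sZ)^+\subseteq G_\ell(\sY)^+$ permutes such components. Apply Lemmas~\ref{lm:sheets}(2) and~\ref{lm:bounded}(2).
\end{proof}

\subsection{Leaves}
Let $x$ be a regular point of $\sX$ and let $\Psi\subseteq\mathbf I$ be Galois stable. Let $T'$ be the identity component of the common kernel, in $T_x\cap\Sp_{2g}$, of the roots belonging to $\Psi$. It is a torus over $\bQ$. Its rational points that are $p$-adically close to $1$ lie in $\Gamma_x$ and are Zariski dense. So we can choose $\gamma\in T'(\bQ)\cap\Gamma_x$ with the same centralizer in $\GL_{2g}$ as $T'$. A \textbf{$\Psi$-leaf} through $x$ is an irreducible component of $\sX\cap\Fix(\gamma)$ containing $x$, for such a $\gamma$.

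\begin{lemma}\label{lm:leaf}
A $\Psi$-leaf $\sF$ satisfies $G_\ell(\sF)\subseteq G_\ell^\Psi$ for all $\ell$. Every stable factor of $\sX$ contained in $G_\ell^\Psi$ is a stable factor of $\sF$.
\end{lemma}
\begin{proof}
For $k\in K_\sF$, the commutator of $k$ and $\gamma$ fixes $\sF$ pointwise. If $k$ is close to $1$, this commutator lies in $K$, which acts freely, so it is trivial. Thus $G_\ell(\sF)$ centralizes $\gamma$, and hence $T'$. The roots outside $\Psi$ are nontrivial on $T'$, because $T'$ contains their coroots. So the centralizer of $T'$ in $G_\ell(\sX)$ has derived group $G_\ell^\Psi$. This proves the first assertion.

If $M\subseteq G_\ell^\Psi$ is a stable factor, then $M^+$ commutes with $\gamma$ and permutes the components of $\sX\cap\Fix(\gamma)$. Also $M$ does not centralize $T_{x,\bQ_\ell}\subseteq\Gar_\ell(\sF)$. Conclude by Lemma~\ref{lm:sheets}(3) and Corollary~\ref{cor:dichotomy}.
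\end{proof}

\subsection{Closed subvarieties of an Ekedahl--Oort stratum}\label{sub:EO}
A proper subvariety of an Ekedahl--Oort stratum is a point. The next result is a substitute for this fact when the subvariety is only closed in $\Ag$.

\begin{proposition}\label{prop:EO}
Let $W$ be irreducible, closed in $\Ag$, and contained in a single Ekedahl--Oort stratum. Then a sheet $\sW$ over $W$ has no stable factor.
\end{proposition}
\begin{proof}
Take a counterexample of least dimension, with a stable factor $M$ at $\ell$. Then $\dim W>0$. Let $\Psi$ be the Galois orbit in the index set $\mathbf I$ of $\sW$ for which $M\subseteq G_\ell^\Psi$. By Lemma~\ref{lm:leaf}, a $\Psi$-leaf is again a counterexample, so it equals $\sW$. The same lemma then gives $\Psi=\mathbf I$. Thus Galois acts transitively on $\mathbf I$.

Let $\theta$ be a Hecke invariant trivialization of a positive power of $\omega$ on the stratum. Let $\overline W$ be the normalization of the closure of $W$ in the minimal compactification. Since $\omega$ is ample, $\theta$ vanishes along some prime divisor of $\overline W$. All such divisors lie over the boundary.

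Let $\mathcal V$ be the set of $\bQ$-valued valuations $v$ of the function field of $\sW$ that lie over one of these divisors and satisfy $v(\theta)=1$. It is a nonempty finite union of $K_\sW$-orbits. It is stable under $S_\sW$, because Hecke correspondences are finite on minimal compactifications and preserve $\omega$ and $\theta$.

For $v\in\mathcal V$, an element $\sigma$ of the inertia group acts on the $\ell$-adic Tate module as $\exp(t_v(\sigma)\nu_v)$. Here $\nu_v\in\Lie G_\ell(\sW)$, and $t_v$ is the $\bQ_\ell$-valued tame character, normalized so that the Kummer character of a function $f$ is $v(f)t_v$. This normalization is unchanged by finite extensions of the function field, so $v\mapsto\nu_v$ is $S_\sW$-equivariant. Hence $\{\nu_v\}$ is a bounded set that is stable under conjugation by $M^+$. It follows that $M$ centralizes every $\nu_v$, so $\nu_v$ has component zero in $\Lie M$.

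By Lemma~\ref{lm:Galois}(2) and transitivity, $\nu_v=0$. This contradicts the criterion of N\'eron--Ogg--Shafarevich, since $v$ is centered on the boundary.
\end{proof}

\section{Rationality of stable factors}\label{sec:rational}
\subsection{The $\bQ$-group attached to a stable factor}\label{sub:Qgroup}
Fix a sheet $\sY$. Let $\Sigma$ be an Ekedahl--Oort stratum of least dimension that meets $Y$, so that $Y\cap\Sigma=Y\cap\overline\Sigma$. The group $S_\sY$ permutes the components of $\sY\cap\pi^{-1}(\overline\Sigma)$. By Lemma~\ref{lm:sheets}(2),
\begin{equation}\label{eq:orbits}
\text{these components form at most $C\deg Y$ orbits under $K_\sY$.}
\end{equation}
Fix one component $\sW$, with geometric generic point $\eta$. Let $J$ be the unitary group of $\End^0(A_\eta)$ for the Rosati involution. It is a $\bQ$-group with compact real points.

Let $M$ be a stable factor of $\sY$ at $\ell$. By Corollary~\ref{cor:dichotomy} and Proposition~\ref{prop:EO}, $M$ centralizes $\Gar_\ell(\sW)$. The isogeny theorem gives $M\subseteq J_{\bQ_\ell}$. Let $I_M$ be the smallest $\bQ$-subgroup of $J$ whose base change to $\bQ_\ell$ contains $M$. Let $K_1\subseteq K_\sY$ be the normalizer of $M$, which has index at most $C$. Put
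\[P=M^+K_1\subseteq S_\sY,\qquad \Delta_0=\Gamma_\eta\cap P.\]

\begin{proposition}\label{prop:Qgroup}
Write $I=I_M$.
\begin{enumerate}
\item The group $I$ is almost $\bQ$-simple, and it is the identity component of the Zariski closure of $\Delta_0$. We have $I_{\bQ_{\ell'}}\subseteq G_{\ell'}(\sY)$ for all $\ell'$.
\item A sheet $\sX\supseteq\sY$ that is stable under $M^+$ is stable under $(I_{\bQ_{\ell'}})^+$ for all $\ell'$.
\item Any two of the groups attached to the stable factors of $\sY$ coincide or commute. For every $\ell'$, each isotropic simple factor $M'$ of $I_{\bQ_{\ell'}}$ is a stable factor of $\sY$, and $I_{M'}=I$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Since $J^\circ$ is anisotropic, $\Gamma_\eta\cap J^\circ(\bQ)$ is cocompact in $J^\circ(\bA_f^p)$. So the set of geometric points $\eta M^+$ has finite image in $Y$. By Lemma~\ref{lm:sheets}(1), $\eta P$ is a finite union of $K_1$-orbits. That is, $\Delta_0$ is cocompact in $P$.

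The Zariski closure of $\Delta_0$ in $J$ has compact real points. So it is reductive, and is the stabilizer of a vector in a representation of $\GL_{2g,\bQ_\ell}$. This vector has bounded $M^+$-orbit, so $M$ fixes it. Thus the identity component $I'$ of the Zariski closure satisfies $M\subseteq I'_{\bQ_\ell}$. From $\Delta_0\subseteq M^+K_\sY$ we get $I'_{\bQ_{\ell'}}\subseteq G_{\ell'}(\sY)$ for all $\ell'$.

In particular $M$ is normal in $I'_{\bQ_\ell}$. So $I$ is normalized by $I'(\bQ)$, and is the simple factor of $(I')^\der$ that contains $M$. The image of $\Delta_0\cap I'(\bQ)$ in $(I'/I)(\bA_f)$ is relatively compact. Since $I'/I$ has compact real points, this image is finite. It is also Zariski dense, so $I'=I$.

(2) By Lemma~\ref{lm:sheets}(1), $S_\sX$ contains a subgroup of finite index in $P$. Hence $\Theta=\Gamma_\eta\cap S_\sX\cap I(\bQ)$ is Zariski dense in $I$. Let $\Omega$ be its closure in $I(\bQ_p)$, a compact $p$-adic Lie group. By Zariski density, $\Lie\Omega$ is an ideal of $\Lie I_{\bQ_p}$ with nonzero image in every simple quotient. So $\Omega$ is open.

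Lemma~\ref{lm:sheets}(4), applied at a closed point of $\sW$, gives $I(\bQ)\cap\Omega\subseteq S_\sX$. This group is cocompact in $I(\bA_f^p)$. Therefore the $I(\bA_f^p)$-translates of $\sX$ have finitely many images in $\Ag$. As $I_{\bQ_{\ell'}}\subseteq G_{\ell'}(\sX)$, Lemma~\ref{lm:bounded}(2) gives the claim.

(3) Let $M''$ be a stable factor of $\sY$ at $\ell'$. By (1), $I(\bQ)$ normalizes $M''$, so $I$ normalizes $I_{M''}$. By symmetry $I_{M''}$ normalizes $I$. Two almost $\bQ$-simple groups that normalize each other coincide or commute.

Now let $M'$ be as in the statement. By (2) with $\sX=\sY$, we have $M'\subseteq\Gst_{\ell'}(\sY)$. So $M'$ fails to commute with some stable factor $M''$. Then $I_{M''}=I$, and $M''$ is a simple factor of $I_{\bQ_{\ell'}}$. Hence $M''=M'$.
\end{proof}

\begin{theorem}\label{thm:model}
Suppose that $G_\ell(\sY)=\Gst_\ell(\sY)$ for one prime $\ell$. Then there are a closed point $y$ of $\sY$ and a semisimple $\bQ$-subgroup $I\subseteq\End^0(A_y)^\times$ with $I_{\bQ_{\ell'}}=G_{\ell'}(\sY)$ for all $\ell'$. A sheet $\sX\supseteq\sY$ that is stable under $G_\ell(\sY)^+$ is stable under $G_{\ell'}(\sY)^+$ for all $\ell'$. In particular, $\sY$ is weakly special.
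\end{theorem}
\begin{proof}
Let $y$ be a closed point of $\sW$. Let $I$ be the product of the groups $I_M$, where $M$ runs over the simple factors of $G_\ell(\sY)$. Then $I_{\bQ_{\ell'}}\subseteq G_{\ell'}(\sY)$ for all $\ell'$, with equality at $\ell$. Since $\dim G_{\ell'}(\sY)$ is independent of $\ell'$, equality always holds. The rest follows from Proposition~\ref{prop:Qgroup}(2).
\end{proof}

\subsection{A small isotropic prime}\label{sub:small}
\begin{proposition}\label{prop:small}
Let $M$ be a stable factor of $\sY$ at $\ell$. If $I=I_M$ is anisotropic at every prime $\ell'<\ell$ other than $p$, then $\ell\leq C\log(2\deg Y)$.
\end{proposition}
\begin{proof}
We may assume that $\ell$ is large in terms of $g,n,p$. Let $d=\dim I$ and $\Delta=S_\sW\cap P$. We bound the number of small elements of $\Delta$ from below and from above.

\emph{Step 1: a rational representation.} An element of $\Delta$ fixes the generic point of the scheme $\sW$. So it normalizes $\End(A_\eta)\otimes\bZ_{(p)}$, and hence $\Delta_0$ and $I$. Its components away from $\ell$ lie in $K$, so it also normalizes $\End(A_\eta)[1/\ell]$. We obtain a homomorphism
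\[\rho:\Delta\longrightarrow\Aut(\Lie I)\]
that preserves a $\bZ[1/\ell]$-lattice and the trace form, which is definite. Over $\bQ_\ell$, the map $\rho(\delta)$ is conjugation by the $\ell$-component of $\delta$. We write $\|\delta\|$ for the norm of this component.

\emph{Step 2: many small elements.} Let $U\subseteq M^+$ be a unipotent line and let $m\geq1$. By \eqref{eq:orbits}, there are at least $\ell^m/(C\deg Y)$ elements $u_i\in U_m$, distinct modulo $U_0$, such that $\sW u_i=\sW u_1k_i$ with $k_i\in K_1$. Put $\delta_i=u_ik_i^{-1}u_1^{-1}\in\Delta$. By \eqref{eq:norm}, $\|\delta_i\|\leq\ell^{cm}$.

Let $Q$ be the group of elements of $M^+$ that act on $\Lie M$ as some element of $K_1$ does. It is compact and normalized by $K_1$. Lemma~\ref{lm:volume}, applied to $QK_1$, gives $[U\cap Q:U_0]\leq C\deg Y$. If $\rho(\delta_i)=\rho(\delta_j)$, then $u_j^{-1}u_i\in Q$. So the $\rho(\delta_i)$ take at least $\ell^m/(C(\deg Y)^2)$ distinct values.

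\emph{Step 3: congruences at the anisotropic primes.} Let $t$ be the number of primes $\ell'<\ell$ other than $p$. For each of them, the group of $\bQ_{\ell'}$-points of the adjoint group of $I$ is a product of groups $D^\times/Z(D)^\times$, with $D$ a division algebra \cite[Theorem 6.5]{PR}. The image of $\prod\mathcal O_D^\times$ has index at most $C$ in $\Aut(\Lie I_{\bQ_{\ell'}})$. Its commutator subgroup is pro-$\ell'$, since the residue fields of the $D$ are commutative.

Let $\Lambda\subseteq\rho(\Delta)$ be the intersection of $\rho(\Delta)$ with these $t$ images. It has index at most $C^t$, and
\begin{equation}\label{eq:cong}
\Tr(aba^{-1}b^{-1})\equiv d\pmod{\ell'}\qquad(a,b\in\Lambda)
\end{equation}
for each of the $t$ primes. Take quotients of those $\rho(\delta_i)$ that lie in a most frequently occurring coset of $\Lambda$. We get a constant $c_1=c_1(g)$ and a set $\Lambda_m\subseteq\Lambda$ of elements $\rho(\delta)$ with $\|\delta\|\leq\ell^{c_1m}$, such that
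\begin{equation}\label{eq:lower}
\#\Lambda_m\geq\ell^m/\bigl(C^{t+1}(\deg Y)^2\bigr).
\end{equation}

\emph{Step 4: the small elements commute.} Take $m=\lfloor\ell/(32c_1\log\ell)\rfloor$. Suppose that $a,b\in\Lambda_m$ do not commute. Their commutator preserves a definite form, so $d-\Tr(aba^{-1}b^{-1})$ is a rational number in $(0,2d]$. Its denominator is a power of $\ell$ that is at most $\ell^{8c_1m}\leq e^{\ell/4}$. By \eqref{eq:cong}, its numerator is divisible by the product of our $t$ primes. This product exceeds $e^{\ell/2}$ by the prime number theorem, which is a contradiction.

\emph{Step 5: conclusion.} Diagonalize the commuting set $\Lambda_m$ over $\overline{\bQ}_\ell$. The valuations of the eigenvalues lie in $\frac1{d!}\bZ$ and have absolute value at most $2c_1m$. So at most $Cm^d$ vectors of valuations occur.

If two elements have the same vector, then their quotient has its characteristic polynomial in $\bZ[X]$, with all roots on the unit circle. These roots are roots of unity of degree at most $d$, so there are at most $C$ such quotients. Hence $\#\Lambda_m\leq Cm^d$.

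Now compare with \eqref{eq:lower}. Since $m\log\ell\geq\ell/C$ and $t\leq C\ell/\log\ell$, we get $\deg Y\geq e^{\ell/C}$ for large $\ell$.
\end{proof}

\section{The Andr\'e--Oort conjecture for all Newton strata}\label{sec:AO}
\subsection{Cutting by Hecke translates}
\begin{lemma}\label{lm:cut}
For every sheet $\sX$ and every $\ell$, there is a hypersurface $H_\ell$ of degree at most $C(\ell\deg X)^c$, containing the singular locus of $X$ but not $X$, with the following property. Let $U\subseteq G_\ell(\sX)$ be a unipotent line that does not stabilize $\sX$, and let $z$ be a point with $zU\subseteq\sX$. Then $\pi(z)\in H_\ell$.
\end{lemma}
\begin{proof}
Let $R=C(\ell\deg X)^{2g}$, with $C$ as in \eqref{eq:norm}. A generic projection shows that the singular locus of $X$ lies in a hypersurface of degree at most $C\deg X$ not containing $X$. By \eqref{eq:translates}, we can therefore choose $H_\ell$ of the required degree, not containing $X$, that contains the singular locus and every $\pi(\sX h)\neq X$ with $\|h\|\leq R$.

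Let $U$ and $z$ be as in the statement. The component of $U$ in $\Gst_\ell(\sX)$ stabilizes $\sX$. So we may replace $U$ by its component in $\Gco_\ell(\sX)$, which is nontrivial. The group $Q=S_\sX\cap\Gco_\ell(\sX)(\bQ_\ell)$ is compact by Lemma~\ref{lm:bounded}(1), and it is normalized by $K_\sX$. Lemma~\ref{lm:volume}, applied to $QK_\sX$, gives $[Q:Q\cap K]\leq\deg X$.

Take the least $m$ with $\ell^m>\deg X$. Then $U_m\not\subseteq Q$, so some $u\in U_m$ has $\sX u\neq\sX$. We have $\|u\|\leq R$ and $z\in\sX\cap\sX u$. If $\pi(\sX u)\neq X$, we are done. Otherwise $z$ lies on two sheets over $X$, so $\pi(z)$ is a singular point of $X$.
\end{proof}

\begin{lemma}\label{lm:enlarge}
Let $\sY\subseteq\sX$, and let $U\subseteq G_\ell(\sY)$ be a unipotent line that stabilizes $\sY$. Then there is a $U$-stable sheet $\sY'$ with $\sY\subseteq\sY'\subseteq\sX$ and $\deg Y'\leq C(\ell\deg X)^c$.
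\end{lemma}
\begin{proof}
If $U$ stabilizes $\sX$, take $\sY'=\sX$. Otherwise $Y\subseteq H_\ell$ by Lemma~\ref{lm:cut}. By Lemma~\ref{lm:sheets}(2), $\sY$ lies in a sheet $\sX_1\subseteq\sX$ over a component of $X\cap H_\ell$. By B\'ezout's theorem, $\deg X_1\leq C(\ell\deg X)^c$. Repeat with $\sX_1$ in place of $\sX$. The process stops after at most $\dim\Ag$ steps.
\end{proof}

\subsection{Proof of the main theorem}
\begin{theorem}\label{thm:exceptional}
For every sheet $\sX$ there is a hypersurface section $X'\subsetneq X$ of degree at most $C(\deg X)^c$, containing the singular locus, with the following property. If $\sZ\subseteq\sX$ and $Z\not\subseteq X'$, then $M^+\subseteq S_\sX$ for every stable factor $M$ of $\sZ$ at every prime.
\end{theorem}
\begin{proof}
Call a stable factor $M$ of a sheet contained in $\sX$ \emph{bad} if $M^+\not\subseteq S_\sX$. Suppose that $\sZ$ has a bad factor. Among the sheets $\sY$ with $\sZ\subseteq\sY\subseteq\sX$ that have a bad factor, choose one of largest dimension. Then choose a bad factor $M$ of $\sY$ at the least possible prime $\ell$.

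By Proposition~\ref{prop:Qgroup}(2) and (3), every isotropic simple factor of $I_M$ at any prime $\ell'$ is a bad factor of $\sY$. So $I_M$ is anisotropic at all $\ell'<\ell$. Proposition~\ref{prop:small} gives
\[\ell\leq C\log(2\deg Y).\]

Choose a unipotent line $U\subseteq M^+$ that does not stabilize $\sX$, and let $\sY'$ be as in Lemma~\ref{lm:enlarge}. By Lemma~\ref{lm:bounded}(1), $U\subseteq\Gst_\ell(\sY')^+$. Hence $\sY'$ has a bad factor, and $\sY'=\sY$ by maximality. Therefore
\[\deg Y\leq C(\ell\deg X)^c.\]

The two inequalities give $\ell\leq C_1\log(2\deg X)$ for some $C_1=C_1(g,n,p)$. Lemma~\ref{lm:cut} shows that $Z\subseteq Y\subseteq H_\ell$. So we may take for $X'$ the intersection of $X$ with the union of the $H_\ell$ for $\ell\leq\max(3,C_1\log(2\deg X))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main:AO}]
Call a Galois stable subset $\Psi\subseteq\mathbf I$ \textbf{admissible} if $G_\ell^\Psi\subseteq\Gst_\ell(\sX)$ for some $\ell$. Let $\Psi$ be admissible, and let $\sF$ be a $\Psi$-leaf through a regular point. Lemma~\ref{lm:leaf} gives $G_\ell(\sF)=\Gst_\ell(\sF)=G_\ell^\Psi$. It also gives $G_{\ell'}(\sF)\subseteq G_{\ell'}^\Psi$ for all $\ell'$, and this is an equality by dimension. By Theorem~\ref{thm:model}, $\sF$ is weakly special, the groups $G_{\ell'}^\Psi$ have a common model over $\bQ$, and $\sX$ is stable under $(G_{\ell'}^\Psi)^+$ for all $\ell'$.

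Looking at a prime where $G_{\ell'}(\sX)$ is split, we see that a union of admissible sets is admissible. Let $\Psi$ be the largest one, and put $N_\ell=G_\ell^\Psi$. Since the regular points are dense, we have proved (1) and (2).

Let $X'$ be as in Theorem~\ref{thm:exceptional}, and let $\sZ$ be as in (3). Choose $\ell$ such that $G_\ell(\sZ)$ is split. All its simple factors are stable, so $G_\ell(\sZ)\subseteq\Gst_\ell(\sX)$ by Theorem~\ref{thm:exceptional} and Lemma~\ref{lm:bounded}(1). Hence the set $\Psi_\sZ$ of Lemma~\ref{lm:Galois}(1) is admissible. Thus $G_{\ell'}(\sZ)\subseteq G_{\ell'}^{\Psi_\sZ}\subseteq N_{\ell'}$ for all $\ell'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Main:cor}]
The first assertion follows from parts (2) and (3) of the theorem, and the second then follows from (1). If $N\neq1$, the closure in question is $X$. If $N=1$, it lies in $X'$, and we apply induction on the dimension to the components of $X'$.
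\end{proof}

\section{The ordinary locus}\label{sec:ordinary}
Let $x$ be an ordinary closed point, with canonical lift $x^\can$. We use Serre--Tate theory as in \cite{Ka}. The $p$-adic Tate module of $x^\can$ is the sum $V^0\oplus V^{\mathrm{et}}$ of its connected and \'etale parts. The rational cocharacter space $\mathfrak u$ of the formal torus $\Ag^{/x}$ is the symmetric part of $\Hom(V^{\mathrm{et}},V^0)\otimes\bQ_p$. The Mumford--Tate group of $x^\can$ is $T_x$, which acts on $\mathfrak u$ by conjugation. The torsion point of the Serre--Tate torus given by $u\in\mathfrak u$ is, up to a sign convention, the abelian variety isogenous to $x^\can$ with Tate lattice $(1+u)(V^0\oplus V^{\mathrm{et}})$.

\subsection{Lifting Tate-linear subvarieties}
\begin{theorem}\label{thm:lift}
Let $R\subseteq\Ag^{/x}$ be a formal subtorus which is a branch at $x$ of a closed irreducible subvariety $Z$. Let $\mathfrak R$ be the subtorus over $W(\bF)$ that lifts $R$. Then the Zariski closure of $\mathfrak R$ in characteristic $0$ is a special subvariety $\mathcal S\ni x^\can$, and $Z$ is a component of its reduction.
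\end{theorem}
\begin{proof}
Let $d=\dim Z$. Choose an affine neighborhood $\Spec B$ of $x$ in the Siegel modular scheme over $\bZ_{(p)}$, with ordinary special fiber. Choose generators $z_1,\dots,z_r$ of $B$. In this proof $C$ may depend on all these data. We claim that the restrictions of the $z_i$ to $\mathfrak R$ have transcendence degree at most $d$ over $\bQ$.

\emph{Step 1: leading coefficients have small degree.} Let $B^\dagger$ be the weak $p$-adic completion of $B$. The pair $(B^\dagger,pB^\dagger)$ is henselian \cite{Et}. The scheme of subgroups of order $p^g$ in $A[p]$ is \'etale over $B$ at the subgroups of multiplicative type. So the kernel of Frobenius lifts over $B^\dagger$. Dividing by it gives a Frobenius lift $\varphi$ of $B^\dagger$, which raises the Serre--Tate coordinates to the $p$-th power \cite[\S4.1]{Ka}.

Let $\tau:B^\dagger\to W(B/p)$ be the Frobenius equivariant lift of the reduction map. By \cite[Proposition 3.2]{DLZ1}, $\tau$ takes values in the overconvergent Witt vectors. That is, the $j$-th component of $\tau(z_i)$ is a polynomial in the generators of degree at most $Cp^j(j+1)$. The corresponding Gauss norms are ultrametric and submultiplicative \cite[\S2]{DLZ2}. Hence, for $s\in\bZ[z_1,\dots,z_r]$ of degree at most $k$, the $j$-th component $s_j$ of $\tau(s)$ has degree at most $Cp^j(k+j)$.

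Suppose that $s|_{\mathfrak R}=p^as'$ with $s'\in\mathcal O(\mathfrak R)$, and let $f\in\mathcal O(R)$ be the reduction of $s'$. Since $\mathfrak R$ is compatible with $\varphi$, the functoriality of $\tau$ gives $s_a|_R=f^{p^a}$. The ring $\mathcal O(R)$ is the completed local ring of the normalization of $Z$ at a smooth point. So its fraction field is separable over $\bF(Z)$, and $f\in\bF(Z)$.

Fix a normal projective model $\overline Z$ of $Z$ over a finite field, containing the normalization of $Z\cap\Spec B$. Then $f$ is defined over that field, and the bound on $\deg s_a$ gives
\[f\in H^0\bigl(\overline Z,(k+a)D\bigr)\]
for a fixed divisor $D$. So there are at most $\exp(C(k+a)^d)$ possibilities for $f$. Moreover, a nonzero $f$ vanishes to order at most $C(k+a)$ at the closed point of $R$.

\emph{Step 2: an auxiliary polynomial.} Suppose that $z_1,\dots,z_{d+1}$ are algebraically independent on $\mathfrak R$, and let $k$ be large. There are at least $\exp(k^{d+2}/C)$ polynomials in these variables of degree at most $k$ with integer coefficients in $[0,e^k]$. By Step 1, their restrictions to $\mathfrak R$ fall into at most $\exp(Ca(k+a)^d)$ classes modulo $p^a$. Taking a difference, we find a polynomial $s$ of degree at most $k$, with coefficients of absolute value at most $e^k$, such that
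\begin{equation}\label{eq:aux}
s|_{\mathfrak R}=p^as',\qquad s'\not\equiv0\bmod p,\qquad a\geq k^{1+1/(d+1)}/C.
\end{equation}

If $s'$ vanishes at all geometric points of $\mathfrak R[p^j]$ in characteristic $0$, then it vanishes on this flat group scheme. In that case its reduction has order at least $p^j$. By Step 1, there is therefore a torsion point $\zeta$ of $\mathfrak R$ of order $p^j\leq Ca$ with $s(\zeta)\neq0$.

\emph{Step 3: the product formula.} The point $\zeta$ is a CM point, linked to $x^\can$ by an isogeny of degree at most $p^{2gj}$. By Faltings' isogeny estimate and his comparison of heights \cite{Fa}, the numbers $z_i(\zeta)$ have Weil height at most $C(j+1)$. So $s(\zeta)$ has height at most $Ck\log a$.

Since $R$ is a branch of an algebraic variety, it is defined over a finite field. Its cocharacter space is thus stable under a power of Frobenius, and hence under $T_x$. Fix a number field $k_0$ over which $x^\can$ is defined, such that $\Gal(\overline{\bQ}/k_0)$ acts on its $p$-adic Tate module through $T_x(\bQ_p)$. By the description of torsion points in terms of lattices, this Galois group permutes the torsion points of $\mathfrak R$.

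So every conjugate of $s(\zeta)$ over $k_0$ is divisible by $p^a$ in $\overline{\bZ}_p$. The height of $s(\zeta)$ equals that of its inverse, so it is at least $a\log p/[k_0:\bQ]$. Thus $a\leq Ck\log a$. This contradicts \eqref{eq:aux} for large $k$, and proves the claim.

The closure $\mathcal S$ is geometrically irreducible, and has dimension at most $d$ by the claim. Its reduction contains $R$, and hence $Z$. So $\dim\mathcal S=d$. The torsion points of $\mathfrak R$ are Zariski dense CM points of $\mathcal S$. Therefore $\mathcal S$ is special by \cite{Ts}. (One may also use \cite[Theorem 4.5]{Mo}.)
\end{proof}

\begin{proposition}\label{prop:linearleaf}
Let $x$ be an ordinary regular point of a sheet $\sX$, let $\Psi$ be admissible, and let $\sF$ be a $\Psi$-leaf through $x$. Then every branch of $\sF$ at $x$ is a formal subtorus.
\end{proposition}
\begin{proof}
We saw that $\sF$ is weakly special with monodromy groups $G_\ell^\Psi$, and that these have a model over $\bQ$. For almost all $\ell$, the group $G_\ell^\Psi$ has no anisotropic factor. Then $(G_\ell^\Psi)^+$ is the image of the $\bQ_\ell$-points of the simply connected cover \cite[\S7.2]{PR}. For the remaining $\ell$, the group $S_\sF$ contains an open subgroup of $G_\ell^\Psi(\bQ_\ell)$ by Lemma~\ref{lm:open}.

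Let $\widetilde T\to T_x$ be the $\bQ$-torus whose cocharacter lattice is spanned by the coroots belonging to $\Psi$. Consider the elements of $\widetilde T(\bQ)$ that are close to $1$ at $p$ and at the finitely many remaining primes. Since $S_\sF$ is closed, their images lie in $\Gamma_x\cap S_\sF$. These elements are dense in an open subgroup of $\widetilde T(\bQ_p)$, which therefore stabilizes the germ of $\sF$ at $x$.

The germ is reduced and fixed by $\gamma$, so it lies in the subtorus fixed by $T'$. The images of $\widetilde T$ and $T'$ generate the identity component of $T_x\cap\Sp_{2g}$. The image of this torus in $\GL(\mathfrak u)$ contains the scalars, because $T_x$ contains the Hodge cocharacter and the homotheties. So every branch is stable under an open subgroup of the scalars $\bZ_p^\times$. By Chai's rigidity theorem \cite{Ch08}, it is a formal subtorus.
\end{proof}

\begin{corollary}\label{cor:ordinary}
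For a generically ordinary closed irreducible subvariety $X$, being special, weakly special and Tate-linear are equivalent.
\end{corollary}
\begin{proof}
Tate-linear implies special by Theorem~\ref{thm:lift}, and special implies weakly special by Proposition~\ref{prop:special}. Suppose that $X$ is weakly special. Then $\Psi=\mathbf I$ is admissible, and the torus $T'$ at an ordinary regular point is central in $\Gar_\ell(\sX)$. By the isogeny theorem, $T'(\bQ)$ lies in the endomorphism algebra of the generic abelian variety. If we choose $\gamma$ $p$-adically close to $1$, the leaf is therefore $\sX$ itself. Apply Proposition~\ref{prop:linearleaf}.
\end{proof}

\subsection{Proof of Conjecture~\ref{conj:AO}}
Now let $p$ be odd. Let $Y$ be a smooth pointed variety mapping to the ordinary locus, with base point over $x$. Let $G_p(Y)$ be its connected overconvergent monodromy group. As in \cite[\S4.2]{J1}, we regard $G_p(Y)$ and the Mumford--Tate groups below as acting on $H_1(x^\can,\bQ_p)$. They all contain $T_x$. We use the following facts.
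\begin{enumerate}
\item[(a)] The dimension of $G_p(Y)$ equals that of the $\ell$-adic arithmetic monodromy group \cite[Theorem 1.2.1]{DA}.
\item[(b)] The group $G_p(Y)$ lies in the generic Mumford--Tate group of a minimal special subvariety whose reduction contains the image of $Y$ \cite[Proposition 4.6]{J1}.
\item[(c)] The smallest subtorus containing the germ of $Y$ has rational cocharacter space $\mathfrak u\cap\Lie G_p(Y)$ \cite[Theorem 4.14]{J1}.
\item[(d)] Let a special subvariety defined by a group $L$ pass through a torsion lift of $x$. Its branch at this lift reduces to the subtorus with rational cocharacter space $\mathfrak u\cap\Lie L_{\bQ_p}$ \cite[Proposition 2.6]{J1}.
\end{enumerate}

\begin{theorem}\label{thm:ordinaryAO}
Conjecture~\ref{conj:AO} holds.
\end{theorem}
\begin{proof}
By \cite[Construction 4.20, Proposition 4.23]{J1}, we may assume the following. A minimal special subvariety whose reduction contains $X$ is a product $\mathcal X=\prod\mathcal X_i$ of special subvarieties of Siegel modular varieties, each with $\bQ$-simple adjoint group. We must show that $X$ is the product of a component of the ordinary reduction of some $\mathcal X_i$ with a subvariety of the remaining factors.

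Apply Theorem~\ref{Main:AO} to the closure of $X$. Ordinary subvarieties of positive dimension are not isotrivial, so the largest admissible set $\Psi$ is nonempty. Let $x$ be an ordinary regular point, and let $\sF$ be a $\Psi$-leaf through $x$. By Proposition~\ref{prop:linearleaf} and Theorem~\ref{thm:lift}, a branch of $\sF$ lifts to a special subvariety $\mathcal S\ni x^\can$ of dimension $\dim F$. Let $L$ and $L_X$ be the generic Mumford--Tate groups of $\mathcal S$ and $\mathcal X$. We claim that $L^\der$ is a normal subgroup of $L_X$.

The conjugates of $T_x$ generate $L$. So \eqref{eq:special} gives $L_{\bQ_\ell}=\Gar_\ell(\sF)=G_\ell^\Psi T_{x,\bQ_\ell}$ whenever $L_{\bQ_\ell}$ is split. Thus the roots of $(L,T_x)$ are those belonging to $\Psi$. Apply (a) and (b) to the smooth ordinary locus of the normalization of $F$, pointed at the chosen branch. We get $L_{\bQ_p}=G_p(F)$, and hence
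\[L_{\bQ_p}\subseteq G_p(X)\subseteq L_{X,\bQ_p}.\]

Choose a smooth curve through $x$, in the cover $X_1$ of \S\ref{sub:mono}, with the same $\ell$-adic monodromy group as $X_1$. Such a curve exists by Bertini's theorem, applied to the finite Frattini quotient of the monodromy. By (a), it also has the same $p$-adic monodromy group. The last assertion of Theorem~\ref{thm:Drinfeld} now shows that $(G_p(X),T_x)$ has the same roots as $(\Gar_\ell(\sX),T_x)$. Hence $L^\der_{\bQ_p}$ is normal in $G_p(X)$.

Let $L'$ be the identity component of the normalizer of $L^\der$ in $L_X$. It is reductive and contains $T_x$, so it defines a special subvariety of $\mathcal X$. Since $G_p(X)\subseteq L'_{\bQ_p}$, facts (c) and (d) show that the reduction of this subvariety contains $X$. By minimality $L'=L_X$, which proves the claim.

So $L^\der$ corresponds to a nonempty set $\mathbf J$ of indices $i$, and $\dim F=\sum_{i\in\mathbf J}\dim\mathcal X_i$. The projection of $F$ to the other factors is generically ordinary and isotrivial, so it is a point. Therefore the ordinary part of $F$ is the product of a point with a component $Y_1$ of the ordinary reduction of $\prod_{i\in\mathbf J}\mathcal X_i$.

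There are finitely many pairs $(\mathbf J,Y_1)$, so one of them occurs for a Zariski dense set of points $x$. For this pair, $X$ is the product of $Y_1$ with a subvariety of the remaining factors. Since $Y_1$ is itself a product of components, this finishes the proof.
\end{proof}

\begin{thebibliography}{EMMV20}
\bibitem[BD21]{BD} G. Binyamini and C. Daw, \emph{Effective computations for weakly optimal subvarieties}, arXiv:2105.12760.
\bibitem[Bos01]{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).
\bibitem[Box15]{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.
\bibitem[Ch95]{Ch95} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. 121 (1995).
\bibitem[Ch03]{Ch03} C.-L. Chai, \emph{Families of ordinary abelian varieties: canonical coordinates, $p$-adic monodromy, Tate-linear subvarieties and Hecke orbits}, preprint, 2003.
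\bibitem[Ch05]{Ch05} C.-L. Chai, \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl. Math. Q. 1 (2005).
\bibitem[Ch08]{Ch08} C.-L. Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. 12 (2008).
\bibitem[CU05]{CU} L. Clozel and E. Ullmo, \emph{\'Equidistribution de sous-vari\'et\'es sp\'eciales}, Ann. of Math. 161 (2005).
\bibitem[D'A20]{DA} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).
\bibitem[DvH22]{DvH} M. D'Addezio and P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.
\bibitem[DLZ11]{DLZ1} C. Davis, A. Langer and T. Zink, \emph{Overconvergent de Rham--Witt cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[DLZ12]{DLZ2} C. Davis, A. Langer and T. Zink, \emph{Overconvergent Witt vectors}, J. Reine Angew. Math. 668 (2012).
\bibitem[DJK18]{DJK} C. Daw, A. Javanpeykar and L. K\"uhne, \emph{Effective estimates for the degrees of maximal special subvarieties}, arXiv:1812.04341.
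\bibitem[De73]{De73} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, in Lecture Notes in Math. 349, 1973.
\bibitem[De80]{De80} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Dr18]{Dr} V. Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).
\bibitem[ER20]{ER} B. Edixhoven and R. Richard, \emph{A mod $p$ variant of the Andr\'e--Oort conjecture}, Rend. Circ. Mat. Palermo 69 (2020).
\bibitem[EY03]{EY} B. Edixhoven and A. Yafaev, \emph{Subvarieties of Shimura varieties}, Ann. of Math. 157 (2003).
\bibitem[EMMV20]{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi and A. Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020).
\bibitem[\'Et02]{Et} J.-Y. \'Etesse, \emph{Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. \'Ec. Norm. Sup\'er. 35 (2002).
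\bibitem[Fa83]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[vH21]{vH} P. van Hoften, \emph{On the ordinary Hecke orbit conjecture}, arXiv:2112.12422.
\bibitem[Ji23]{J1} R. Jiang, \emph{$p$-adic monodromy and mod $p$ unlikely intersections, I}, arXiv:2308.06854.
\bibitem[Ji25]{J2} R. Jiang, \emph{$p$-adic monodromy and mod $p$ unlikely intersections, II}, arXiv:2512.00687.
\bibitem[JS26]{JS} R. Jiang and A. N. Shankar, \emph{$S$-integrality for families of ordinary K3 surfaces and algebraicity theorems}, arXiv:2609.25703.
\bibitem[Ka81]{Ka} N. Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. 868, 1981.
\bibitem[Ki17]{Ki} M. Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).
\bibitem[KY14]{KY} B. Klingler and A. Yafaev, \emph{The Andr\'e--Oort conjecture}, Ann. of Math. 180 (2014).
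\bibitem[Lan13]{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.
\bibitem[Mo98]{Mo} B. Moonen, \emph{Linearity properties of Shimura varieties, II}, Compositio Math. 114 (1998).
\bibitem[Oo74]{Oo74} F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. 24 (1974).
\bibitem[Oo01]{Oo01} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, 2001.
\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem[Pr82]{Pr} G. Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982).
\bibitem[Qiu22]{Qiu} C. Qiu, \emph{Linearity on ordinary Siegel moduli schemes and joint unlikely almost intersections}, arXiv:2209.05018.
\bibitem[Ts18]{Ts} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. 187 (2018).
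\bibitem[Ul14]{Ul} E. Ullmo, \emph{Applications du th\'eor\`eme d'Ax--Lindemann hyperbolique}, Compos. Math. 150 (2014).
\bibitem[Za14]{Za} Yu. G. Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. 12 (2014).
\end{thebibliography}
\end{document}
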